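\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{fullpage}
\usepackage{microtype}
\usepackage{hyperref}
\usepackage{thmtools,thm-restate}
\usepackage[linesnumbered,ruled]{algorithm2e}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}

\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\bbr}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\Sketch}{\mathsf{Sketch}}
\newcommand{\Trace}{\mathsf{Trace}}
\newcommand{\Diff}{\mathsf{Diff}}

\begin{document}
\title{A quantum-inspired sublinear algorithm for semidefinite programs\\ with cubic dependence on the precision}
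\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a classical sublinear-time algorithm for semidefinite programs (SDPs) of arbitrary rank. Let $A_1,\ldots,A_m$ be symmetric $n\times n$ matrices of norm at most $1$ with at most $s$ nonzero entries per row. Our algorithm finds an explicit density matrix $X$ that maximizes $\min_i\tr(A_iX)$ up to additive error $\epsilon$, together with a dual solution, in time $\tO(ns/\epsilon^{3}+ms/\epsilon^{2})$. The best previous bound in this setting is $\tO(ns/\epsilon^{4.5}+ms/\epsilon^{2})$, due to Brand\~ao, Dalzell, Gily\'en, and Vasconcelos~\cite{BDGV26}. The algorithm uses the input only by multiplying a row of some $A_i$ with a vector, and it does so $\tO(n/\epsilon^3+m/\epsilon^2)$ times. We prove that this number is optimal up to logarithmic factors, in both terms, among all randomized algorithms that output an explicit solution. Like the method of Chia, Lin, and Wang~\cite{CLW18} for low-rank linear systems, our algorithm evaluates a succinct low-rank description by length-squared sampling. We do this for differences between the iterates of the solver.
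\end{abstract}

\section{Introduction}

Semidefinite programming is a basic tool in optimization, approximation algorithms, and quantum information. In its normalized form, the input consists of symmetric matrices $A_1,\ldots,A_m\in\bbr^{n\times n}$ of norm at most $1$, and the goal is to find a positive semidefinite matrix $X$ of trace $1$ that maximizes $\min_i\tr(A_iX)$ up to error $\epsilon$. When the matrices are diagonal, this is a zero-sum game. Grigoriadis and Khachiyan~\cite{GK95} solved that case in time $\tO((n+m)/\epsilon^2)$, which is sublinear in the size of the input.

For general matrices with $s$ nonzero entries per row, first-order methods such as those of Arora and Kale~\cite{AK16} and Carmon \textit{et al.}~\cite{CDST19} read all $mns$ entries. Garber and Hazan~\cite{GH16} obtained time $\tO(ns/\epsilon^{4.5}+mF^2/\epsilon^2)$, where $F=\max_i\norm{A_i}_F$ can be as large as $\sqrt n$. Quantum algorithms avoid the product $mn$ without any bound on $F$~\cite{BKL19,AG19}, and the one of van Apeldoorn and Gily\'en~\cite{AG19} takes time $\tO(s\sqrt n/\epsilon^5+s\sqrt m/\epsilon^4)$. Recently, Brand\~ao, Dalzell, Gily\'en, and Vasconcelos~\cite{BDGV26} avoided this product classically. Their running time is
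\begin{align}\label{eq:bdgv}
\tO\left(\frac{ns}{\epsilon^{2.5}}\min\left\{\frac1{\epsilon^2},\,m,\,\frac ns\right\}+\frac{ms}{\epsilon^2}\right),
\end{align}
which is $\tO(ns/\epsilon^{4.5}+ms/\epsilon^2)$ for large sparse instances. This settles the dependence on $m$ and $n$. It leaves open the dependence on $\epsilon$, and in particular whether SDPs can be solved as cheaply as zero-sum games. We lower the exponent from $4.5$ to $3$. We also show that $3$ is the correct exponent for algorithms that access the input through products of rows with vectors and that write down a solution.

One step of our algorithm resembles the linear system solver of Chia, Lin, and Wang~\cite{CLW18}, which builds on Frieze, Kannan, and Vempala~\cite{FKV04} and Tang~\cite{T19}. That solver replaces a large matrix by a succinct description with few columns, and estimates bilinear forms $x^TAy$ in these columns by length-squared sampling. Only the vectors are sampled, and the matrix $A$ in the middle is merely queried. The method has been applied to SDPs whose constraints have low rank or small Frobenius norm~\cite{CLLW20,CGL20}, with running time $\tO(F^{22}/\epsilon^{46}+mF^{14}/\epsilon^{28})$ under sampling access to the input. Here neither the constraints nor the iterates have low rank. However, the square root of a density matrix has Frobenius norm $1$, and the square roots of two nearby iterates differ by a matrix of small Frobenius norm. We sketch and sample these differences, and we design an iteration in which they are small on every time scale at once.

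Several other known ideas enter the proof. Our low-rank description is the Hutch++ sketch of Meyer \textit{et al.}~\cite{MMMW21}. Sketching differences, and arranging them in a binary tree, comes from dynamic trace estimation~\cite{DM21,WZZ22}, where a slowly changing sequence of matrices is given as input. Sharing one sampled coordinate among all constraints and clipping the result appear in~\cite{CHW12,BDGV26}, and sampling from a difference of iterates appears in~\cite{CJST19}. Our iteration is a variant of mirror-prox~\cite{Nem04}, which was randomized for SDPs in~\cite{BBN13}, and its anchors resemble those of gradient sliding~\cite{Lan16}. We apply matrix exponentials by combining~\cite{GHJ16} and~\cite{OSV12}.

\subsection{Notations, problem definition, and main results}

We write $\norm{M}$, $\norm{M}_F$, and $\norm{M}_1$ for the spectral, Frobenius, and trace norms of a matrix $M$, and $\ip{M}{M'}=\tr(M^TM')$. Rows, columns, and entries are denoted by $M(j,\cdot)$, $M(\cdot,l)$, and $M(j,l)$. A \emph{density matrix} is a positive semidefinite matrix of trace $1$. A \emph{sign matrix} has independent uniform $\pm1$ entries. We assume $m,n\ge2$ and $\epsilon\le1/2$. The notation $\tO$ hides factors polylogarithmic in $mn/\epsilon$.

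The input matrices $A_1,\ldots,A_m$ are real symmetric with $\norm{A_i}\le1$. We put $A_0=I$ and $A(c)=\sum_{i=1}^mc(i)A_i$ for $c\in\bbr^m$. Let $\cZ$ be the set of pairs $(X,y)$ of an $n\times n$ density matrix and a probability vector in $\bbr^m$. Define
\[
\val=\max_X\min_{1\le i\le m}\tr(A_iX)=\min_y\lambda_{\max}(A(y)),\qquad
\gap(X,y)=\lambda_{\max}(A(y))-\min_{1\le i\le m}\tr(A_iX).
\]
We call $X$ \emph{$\epsilon$-optimal} if $\tr(A_iX)\ge\val-\epsilon$ for all $1\le i\le m$. This holds whenever $\gap(X,y)\le\epsilon$ for some $y$. A \emph{row product} is a query that specifies $i$, $j$, and $v\in\bbr^n$ and returns the number $A_i(j,\cdot)v$. A matrix-vector product $A_iv$ consists of $n$ row products.

Our first theorem gives the algorithm.

\begin{restatable}{theorem}{mainupper}\label{thm:upper}
There is a randomized algorithm that outputs a probability vector $y$ and a matrix $V$ with $n$ rows, $\tO(1/\epsilon)$ columns, and $\norm{V}_F=1$, such that $\gap(VV^T,y)\le\epsilon$ with probability at least $9/10$. It uses
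\[
\tO\left(\frac{n}{\epsilon^3}+\frac{m}{\epsilon^2}\right)
\]
row products and other operations. Under Assumption~\ref{asmp:sparse}, it runs in time $\tO(ns/\epsilon^3+ms/\epsilon^2)$.
\end{restatable}

The second theorem shows that neither term can be improved.

\begin{restatable}{theorem}{mainlower}\label{thm:lower}
There is a constant $\epsilon_0>0$ such that the following holds for $\epsilon\le\epsilon_0$, $m\ge\epsilon^{-2}$, and $n\ge\epsilon^{-3}\ln m$. Every adaptive randomized algorithm that accesses the input by row products, and on every input outputs an $\epsilon$-optimal density matrix with probability at least $2/3$, needs
\[
\Omega\left(\frac{n}{\epsilon^3}+\frac{m}{\epsilon^2}\right)
\]
row products in the worst case.
\end{restatable}

\noindent\textbf{Remarks:}
\begin{enumerate}
\item For an SDP in standard form with primal radius $R_p$, dual radius $R_d$, and error $\varepsilon$, Theorem~\ref{thm:upper} gives time $\tO(ns\gamma^3+ms\gamma^2)$ with $\gamma=R_pR_d/\varepsilon$ (Subsection~\ref{subsec:standard}). The other two regimes of Eq.~\eqref{eq:bdgv} also improve (Subsection~\ref{subsec:dense}).
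\item In Theorem~\ref{thm:lower}, the output may have any representation that determines $X$ without further queries. We do not claim the bound for algorithms that only estimate $\val$, or whose description of $X$ refers to the input matrices.
\item Theorem~\ref{thm:lower} counts row products, and its hard instances contain dense rows. It is not a lower bound on the time for sparse inputs. Counting entries cannot give such a bound with exponent $3$, because our algorithm reads only $\tO((n+m)s/\epsilon^2)$ distinct entries.
\item A complex Hermitian input reduces to a real one by identifying $\mathbb{C}^n$ with $\bbr^{2n}$. This preserves quadratic forms and at most doubles $n$ and $s$.
\end{enumerate}

\subsection{Outline of the algorithm}

The algorithm makes $\tO(1/\epsilon)$ steps. Each matrix iterate is a Gibbs state $X=e^H/\tr e^H$, where $H$ is a combination of $\tO(1/\epsilon^2)$ sampled constraints. We store only the coefficients of $H$. Applying $X^{1/2}$ to a vector, up to a scalar, takes $\tO(n/\epsilon^2)$ row products (Lemma~\ref{lem:exp}). Hence we can afford only polylogarithmically many such applications per step on average. This is too few to estimate the numbers $\tr(A_iX)$ accurately from scratch in every step.

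\paragraph{Sampling a difference.} Let $X$ and $X'$ be Gibbs states with $\norm{X^{1/2}-X'^{1/2}}_F=\rho$. With $\tO(k)$ applications of their square roots we build a description of $X-X'$ of rank $\tO(k)$. Length-squared sampling from this description estimates all $\tr(A_i(X-X'))$ with random error $\rho/k$ and bias at most about $\epsilon\rho$ (Lemma~\ref{lem:diff}).

\paragraph{Keeping the differences small.} For each $\ell$ we keep an \emph{anchor} that changes once every $2^\ell$ steps. The current iterate is the slowest anchor plus a telescoping sum of differences between anchors. We estimate the difference at level $\ell$ with $k=2^\ell$ and reuse the estimate for $2^\ell$ steps. Every level then costs $\tO(1)$ applications per step, and each estimate adds about $(k\cdot\rho/k)^2=\rho^2$ to the error. Every step is pulled towards all the anchors, and this produces negative terms in the analysis that cancel the terms $\rho^2$ (Lemma~\ref{lem:epoch}).

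\section{Input access and data structure}\label{sec:access}

We use the same access to the input as~\cite{BDGV26}.

\begin{assumption}\label{asmp:sparse}
Each row of each $A_i$ has at most $s$ nonzero entries. Given $i$ and $j$, we can list the positions and values of the nonzero entries of $A_i(j,\cdot)$ in time $O(s)$.
\end{assumption}

A row product with a vector held in memory then takes time $O(s)$. Operations on real numbers have unit cost, and the \emph{cost} of a procedure is its number of row products and other operations.

We need no sampling access to the input, because we sample only from matrices that we have computed. Given $U\in\bbr^{n\times r}$, we place the squares of its entries at the leaves of a binary tree of partial sums, as in~\cite{KP17,CLW18}. Building the tree takes time $O(nr)$. Afterwards, a position $(j,l)$ can be drawn with probability $U(j,l)^2/\norm{U}_F^2$ in logarithmic time.

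\section{Technical lemmas}\label{sec:lemmas}

This section collects facts about Gibbs states, the sampling tools, and a routine for matrix exponentials.

\subsection{Distance between Gibbs states}

We identify a pair $(H,w)$ of a symmetric $n\times n$ matrix and a vector in $\bbr^m$ with the block-diagonal matrix $H\oplus\mathrm{diag}(w)$. Norms, inner products, and functions of pairs refer to this matrix. Define
\[
\Phi(X,y)=\Bigl(A(y),\,-\bigl(\tr(A_iX)\bigr)_{i=1}^m\Bigr),\qquad
\Gamma(H,w)=\Bigl(\frac{e^H}{\tr e^H},\,\frac{e^{w}}{\sum_ie^{w(i)}}\Bigr).
\]
The map $\Phi$ is linear, $\ip{\Phi(z)}{z}=0$ for every pair $z$, and $\gap(z)=\max_{u\in\cZ}\ip{\Phi(z)}{u}$ for $z\in\cZ$. For $z,z'\in\cZ$, let
\[
D(z\|z')=\ip{z}{\ln z-\ln z'},\qquad \dist(z,z')=\norm{z^{1/2}-z'^{1/2}}_F\le2.
\]

\begin{lemma}\label{lem:dist}
Let $u,z,z'\in\cZ$. Then the following statements hold:
\begin{enumerate}
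\item $\frac14\norm{z-z'}_1^2\le D(z\|z')$ and $\dist(z,z')^2\le D(z\|z')$.
\item Each block of $z-z'$ has trace norm at most $2\dist(z,z')$. Hence $\norm{\Phi(z-z')}\le2\dist(z,z')$.
\item If $z=\Gamma(h)$ and $z'=\Gamma(h')$, then $\ip{h'-h}{u-z'}=D(u\|z)-D(u\|z')-D(z'\|z)$. In particular, $\ip{h-h'}{z-z'}=D(z\|z')+D(z'\|z)$.
\item The function $h\mapsto D(u\|\Gamma(h))$ is convex and is at most $\ln(mn)+4\norm{h}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For density matrices we have Pinsker's inequality $D(X\|X')\ge\frac12\norm{X-X'}_1^2$, and also
\[
D(X\|X')\ge-2\ln\tr(X^{1/2}X'^{1/2})\ge\norm{X^{1/2}-X'^{1/2}}_F^2
\]
(see~\cite{CL14}). Adding the two blocks gives statement 1. For statement 2, note that $X-X'$ is the symmetric part of $(X^{1/2}-X'^{1/2})(X^{1/2}+X'^{1/2})$, and use $\norm{BC}_1\le\norm{B}_F\norm{C}_F$.

In statement 3, the right-hand side equals $\ip{\ln z'-\ln z}{u-z'}$. On each block, $\ln z'-\ln z$ differs from $h'-h$ by a multiple of the identity, and $u-z'$ has trace zero. The second identity is the case $u=z$. Statement 4 follows from the convexity of $H\mapsto\ln\tr e^H$ and from $e^H/\tr e^H\succeq e^{-2\norm{H}}I/n$, applied to both blocks.
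\end{proof}

\subsection{Sampling techniques}

We use three known inequalities. The first follows from the uniform smoothness of Schatten norms, the second is a consequence of the Hanson--Wright inequality, and the third is approximate matrix multiplication in terms of stable rank.

\begin{lemma}\label{lem:known}
The following statements hold:
\begin{enumerate}
\item \textup{(\cite{BCL94,JN08})} There is $\kappa=O(\log(m+n))$ such that every martingale difference sequence $w_1,w_2,\ldots$ of symmetric matrices of dimension at most $m+n$ satisfies $\E\norm{\sum_\alpha w_\alpha}^2\le\kappa\sum_\alpha\E\norm{w_\alpha}^2$.
\item \textup{(\cite{RV13})} For a square matrix $K$, a sign vector $g$, and $x\ge1$, we have $\Pr(|g^TKg-\tr K|>x\norm{K}_F)\le2e^{-cx}$, where $c>0$ is an absolute constant.
\item \textup{(\cite{CNW16})} Let $\norm{T}\le1$ and $\norm{T}_F^2\le r$. For some $r'=O(r+\log(1/\delta))$, a sign matrix $G$ with $r'$ columns satisfies $\norm{T(GG^T/r'-I)T^T}\le1/2$ with probability at least $1-\delta$.
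\end{enumerate}
\end{lemma}

The next lemma is a version of the estimator for $x^TAy$ in~\cite{CLW18}. As in~\cite{BDGV26}, we sample on one side only, so that the variance depends on $\norm{A_i}$ and not on $\norm{A_i}_F$. We control the bias separately, because it must be much smaller than the random error.

\begin{lemma}\label{lem:sample}
Let $U,V\in\bbr^{n\times r'}$ be given, let $\sigma=\norm{U}_F\norm{V}_F$, and let $a(i)=\tr(U^TA_iV)$ for $0\le i\le m$. For integers $1\le r\le K$, we can compute at cost $\tO(nr'+mrK)$ a random vector $\hat a$ with
\[
\norm{\E\hat a-a}_\infty\le\frac{\sigma}{K},\qquad
\bigl(\E\norm{\hat a-a}_\infty^2\bigr)^{1/2}=O\Bigl(\frac{\sigma\log m}{r}\Bigr).
\]
\end{lemma}
\begin{proof}
We may assume $\sigma>0$. Draw $(j,l)$ with probability $U(j,l)^2/\norm{U}_F^2$, and for every $i$ set
\[
Z_i=\norm{U}_F^2\,\frac{A_i(j,\cdot)V(\cdot,l)}{U(j,l)}.
\]
Then $\E Z_i=a(i)$ and $\E Z_i^2\le\norm{U}_F^2\norm{A_iV}_F^2\le\sigma^2$. Clip $Z_i$ to $[-K\sigma,K\sigma]$. This changes its mean by at most $\E Z_i^2/(K\sigma)\le\sigma/K$. Let $\hat a(i)$ be the average of the clipped values over $rK$ independent draws. By Bernstein's inequality, for $x\ge1$ we have with probability at least $1-2e^{-x}$ that
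\[
|\hat a(i)-\E\hat a(i)|=O\Bigl(\sigma\sqrt{\frac{x}{rK}}+\frac{K\sigma x}{rK}\Bigr)=O\Bigl(\frac{\sigma x}{r}\Bigr).
\]
Take a union bound over $i$ and integrate the tail.
\end{proof}

\subsection{Applying a matrix exponential}

The next lemma combines stochastic shift-and-invert~\cite{GHJ16} with rational approximation~\cite{OSV12}.

\begin{lemma}\label{lem:exp}
Let $H=A(c)$, where $c$ has at most $T$ nonzero entries and $\norm{c}_1\le\Lambda$ with $\Lambda\ge1$. Each of the following tasks can be done with probability at least $1-\delta$ at cost $O(m)+n(T+\Lambda^2)\,\mathrm{polylog}(mn\Lambda/(\eta\delta))$:
\begin{enumerate}
\item Find $\nu$ with $1\le\nu-\lambda_{\max}(H)\le4$.
\item Given such a $\nu$ and a vector $v$, compute $e^{(H-\nu I)/2}v$ with error at most $\eta\norm{v}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume $c\ne0$. We first solve $Px^*=b$ for a matrix $P=\nu I-H\succeq I$. Draw $i$ with probability $|c(i)|/\norm{c}_1$ and let $\hat P=\nu I-\norm{c}_1\sgn(c(i))A_i$. Then $\E\hat P=P$ and $\norm{\hat P}\le\beta:=|\nu|+\Lambda$. Start from $x=0$ and repeat $x^+=x-\tau(\hat Px-b)$ with fresh $\hat P$ and $\tau=1/(100\beta^2)$. Since $\hat Px-b=\hat P(x-x^*)+(\hat P-P)x^*$,
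\[
\E\norm{x^+-x^*}^2\le(1-2\tau+2\tau^2\beta^2)\norm{x-x^*}^2+8\tau^2\beta^2\norm{x^*}^2
\le(1-\tau)\norm{x-x^*}^2+0.08\,\tau\norm{x^*}^2.
\]
After $\lceil3/\tau\rceil$ steps, the mean squared error is at most $\norm{x^*}^2/4$. Now compute $b-Px$ exactly with $T$ matrix-vector products, and solve for the correction in the same way. Each repetition divides the mean squared error by $4$. By Markov's inequality, we reach relative error $\eta'$ with probability $1-\delta'$ using $O((T+\beta^2)\log(1/(\eta'\delta')))$ matrix-vector products.

For task 1, start from $\nu=\Lambda+1$. For a Gaussian vector $g$ and a suitable $p=O(\log(n/\delta'))$, the number $\norm{P^{-p}g}^{1/p}$ is within a factor $1.1$ of $\norm{P^{-1}}$ with probability $1-\delta'$. Thus $p$ solves with $\eta'=(n\Lambda/\delta')^{-O(p)}$ give a number $\phi$ with $\phi\le\nu-\lambda_{\max}(H)\le2\phi$. If $\phi\le2$, we stop. Otherwise we decrease $\nu$ by $\phi/2$. This keeps $\nu-\lambda_{\max}(H)\ge1$ and multiplies it by at most $3/4$, so there are $O(\log(2\Lambda))$ rounds.

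For task 2, for every sufficiently large $p$ there is a polynomial $f$ of degree $p$ with
\[
|e^{-x}-f((1+x/p)^{-1})|=O(p2^{-p})\quad\text{for all }x\ge0
\]
\cite{SSV75,OSV12}. Chebyshev interpolation finds such a polynomial at the loss of a factor $O(\log p)$. Its coefficients are at most $2^{O(p)}$ in absolute value, since it is bounded on $[0,1]$. Take $p=O(\log(1/\eta))$, and apply $f$ to $(I+P/(2p))^{-1}=2p((\nu+2p)I-H)^{-1}$. This needs $p$ solves with $\eta'=2^{-O(p)}$ and $\beta=O(\Lambda+p)$. In both tasks, a union bound determines $\delta'$.
\end{proof}

\section{Sampling a low-rank description of a difference}\label{sec:diff}

In this section, we give the subroutine that estimates $\Phi(\Gamma(h)-\Gamma(h'))$. Fix $N=2^L\ge8$, which will be $\tO(1/\epsilon)$, and set
\[
\xi=N^{-2},\qquad\theta=\frac{1}{2\sqrt{\kappa+2}}.
\]
We call $h=(A(c),w)$ \emph{admissible} if $\norm{c}_1=\tO(N)$ and $c$ has $\tO(N^2)$ nonzero entries. It is stored as the pair $(c,w)$. All products with exponentials are computed by Lemma~\ref{lem:exp} with $\eta=\delta=(mnN)^{-c_1}$, where $c_1$ is a sufficiently large constant. For admissible $h$, each of them costs $\tO(nN^2+m)$.

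Three kinds of steps can fail, each with probability at most $\delta$: the tasks of Lemma~\ref{lem:exp}, the choice of $Q$ in Algorithm~\ref{alg:sketch}, and the scaling in Algorithm~\ref{alg:diff}. \emph{In the analysis, we replace the result of a failed step by a correct one.} All expectations refer to this modified run. The main algorithm has $\tO(N)$ such steps, so the true run agrees with the modified run with probability at least $0.99$.

\begin{algorithm}[ht]
\SetKwInOut{Input}{input}
\Input{A symmetric matrix $C$ with $\norm{C}_F\le3$ that can be applied to vectors, and an integer $r$}
Draw an $n\times r'$ sign matrix $G$, with $r'$ as in statement 3 of Lemma~\ref{lem:known}\;
Compute $CG$ and a matrix $Q$ whose columns are an orthonormal basis of its column space\;
Draw a new $n\times r$ sign matrix $G'$\;
Output the concatenation $W=\bigl[\,Q,\ (I-QQ^T)G'/\sqrt r\,\bigr]$\;
\caption{$\Sketch(C,r)$\label{alg:sketch}}
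\end{algorithm}

Given $r$ and $K$, let $\Trace(B,C)$ be the following procedure. It computes $W=\Sketch(C,r)$, and then applies Lemma~\ref{lem:sample} to $U=CW$ and $V=BW$. The matrix $VU^T$ is our low-rank description of $BC$, and the output estimates $\tr(CA_iB)$ for $0\le i\le m$. Every call uses fresh randomness.

\begin{algorithm}[ht]
\SetKwInOut{Input}{input}
\Input{Admissible $h=(H,w)$ and $h'=(H',w')$, and an integer $1\le k\le N$}
$r\leftarrow\omega k$ and $K\leftarrow\omega N$, where $\omega=\lceil c_0\ln m/\theta\rceil$ for a large constant $c_0$\;
Find $\nu$ for $H$ by Lemma~\ref{lem:exp}. Let $G$ be a sign matrix with $r_0=O(\log^2(1/\delta))$ columns, divided by $\sqrt{r_0}$. Define $M=e^{(H-\nu I)/2}/\norm{e^{(H-\nu I)/2}G}_F$. Define $M'$ from $H'$ in the same way, using the same $G$\;\label{step:scale}
$\hat b\leftarrow\Trace(M-M',M+M')$ and $\hat a\leftarrow\Trace(M',M')$\;
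Let $\hat\tau_1,\ldots,\hat\tau_J$ be the entries with index $0$ from $J=\lceil\log_2K\rceil$ calls to $\Trace(M,M)$. Set $\hat\iota=\sum_{p=0}^{J}\prod_{l=1}^p(1-\hat\tau_l)$. Obtain $\hat\iota'$ from $M'$ in the same way\;
$\hat v(i)\leftarrow\hat\iota\,\bigl(\hat b(i)-\hat b(0)\,\hat\iota'\,\hat a(i)\bigr)$ for $1\le i\le m$\;
Compute the vector parts $y,y'$ of $\Gamma(h),\Gamma(h')$. Draw $q=\lceil32\kappa k^2/\theta^2\rceil$ indices $i$ with probabilities proportional to $|y(i)-y'(i)|$. Let $\hat A$ be the average of the matrices $\norm{y-y'}_1\sgn(y(i)-y'(i))A_i$, with $\hat A=0$ if $y=y'$\;
Output $(\hat A,-\hat v)$, where $\hat A$ is stored by its coefficients\;
\caption{$\Diff(h,h',k)$\label{alg:diff}}
\end{algorithm}

The guarantee of Algorithm~\ref{alg:diff} is the key lemma of this section.

\begin{lemma}\label{lem:diff}
Let $h,h'$ be admissible, $z=\Gamma(h)$, $z'=\Gamma(h')$, and $\rho=\dist(z,z')+\xi$. The output $d$ of $\Diff(h,h',k)$ satisfies
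\[
\norm{\E d-\Phi(z-z')}\le\frac{\theta\rho}{N},\qquad\E\norm{d-\E d}^2\le\frac{\theta^2\rho^2}{k^2}.
\]
The matrix part of $d$ is $A(c)$, where $\norm{c}_1\le2$ and $c$ has $\tO(k^2)$ nonzero entries. The cost is $\tO(k(nN^2+mN))$.
\end{lemma}

Before the proof, we analyze the sketch. We call $Q$ \emph{correct} if $\norm{(I-QQ^T)C}^2\le10/r$. For example, $r$ leading singular vectors of $C$ are correct.

\begin{lemma}\label{lem:sketch}
In Algorithm~\ref{alg:sketch}, $Q$ is correct with probability at least $1-\delta$. Fix a correct $Q$ and a symmetric matrix $B$, and let $e_i=\tr(W^TCA_iBW)-\tr(CA_iB)$. Then $\E e_i=0$ and
\[
\Bigl(\E\max_{0\le i\le m}e_i^2\Bigr)^{1/2}=O\Bigl(\frac{\norm{B}_F\log m}{r}\Bigr),\qquad
\E\bigl[\norm{CW}_F^2\norm{BW}_F^2\bigr]\le27\norm{B}_F^2.
\]
\end{lemma}
\begin{proof}
The matrix $T=(C^2+\frac9rI)^{-1/2}C$ has $\norm{T}\le1$ and $\norm{T}_F^2\le r$. By statement 3 of Lemma~\ref{lem:known}, with probability at least $1-\delta$ we have $C^2-CGG^TC/r'\preceq\frac12(C^2+\frac9rI)$, that is,
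\[
C^2\preceq\frac2{r'}CGG^TC+\frac9rI.
\]
Each column of $CG$ is computed with error $O(\eta\sqrt n)$. Hence every unit vector $x$ with $Q^Tx=0$ has $\norm{Cx}^2\le O(n\eta^2)+9/r\le10/r$.

Let $\Pi=I-QQ^T$ and $K_i=\Pi CA_iB\Pi$, so that $\norm{K_i}_F\le\sqrt{10/r}\,\norm{B}_F$. If $g_1,\ldots,g_r$ are the columns of $G'$, then
\[
e_i=\frac1r\sum_{l=1}^r\bigl(g_l^TK_ig_l-\tr K_i\bigr).
\]
This is a centered quadratic form in the entries of $G'$, and its matrix has Frobenius norm $\norm{K_i}_F/\sqrt r\le\sqrt{10}\,\norm{B}_F/r$. Statement 2 of Lemma~\ref{lem:known} and a union bound give the first estimate. Similarly, $\norm{BW}_F^2$ has mean $\norm{B}_F^2$ and variance at most $2\norm{\Pi B^2\Pi}_F^2/r$. Thus $\E\norm{BW}_F^4\le3\norm{B}_F^4$, and likewise for $C$. The Cauchy--Schwarz inequality gives the second estimate.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:diff}]
Write $z=(X,y)$, $z'=(X',y')$, $R=X^{1/2}$, and $R'=X'^{1/2}$. By statement 2 of Lemma~\ref{lem:known}, with probability $1-\delta$, multiplying by the matrix $G$ of step~\ref{step:scale} changes the Frobenius norms of $R$, $R'$, and $R-R'$ by at most $5\%$. Since $\norm{e^{(H-\nu I)/2}}_F\ge e^{-2}$, we have $M=R/\beta$ with $|\beta-\norm{RG}_F|=O(\eta\sqrt n)$, and likewise $M'=R'/\beta'$. Hence $\beta,\beta'\in[0.9,1.1]$ and $|\beta-\beta'|\le1.05\rho$. With $\tau=\tr M^2$ and $\tau'=\tr M'^2$, it follows that
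\begin{align}\label{eq:scaling}
|1-\tau|\le\tfrac14,\qquad|1-\tau'|\le\tfrac14,\qquad\norm{M-M'}_F\le3\rho.
\end{align}
The scaling is correct if Eq.~\eqref{eq:scaling} holds. We condition on $M$ and $M'$. Note that $\norm{M\pm M'}_F\le3$.

Call an estimate \emph{accurate at scale $\sigma$} if, in the norm $\norm{\cdot}_\infty$, its target has size $O(\sigma)$, its bias is $O(\sigma/K)$, and its root mean squared error is $O(\sigma\log m/r)$. The implied constants are absolute. A sum of two estimates that are accurate at scale $\sigma$ is accurate at scale $\sigma$. The product of independent scalar and vector estimates, accurate at scales $\sigma_1$ and $\sigma_2$, is accurate at scale $\sigma_1\sigma_2$.

For $\norm{B}_F,\norm{C}_F\le3$, the output of $\Trace(B,C)$ is accurate at scale $\norm{B}_F+\xi$. To see this, apply Lemma~\ref{lem:sample} conditionally on $U$ and $V$, and then apply Lemma~\ref{lem:sketch}. Since $\norm{W}_F^2\le2n$, the errors in computing $U$ and $V$ change $\tr(U^TA_iV)$ and $\norm{U}_F\norm{V}_F$ by only $O(n\eta)\le\xi/K$.

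For symmetric matrices, $\tr((M+M')A_i(M-M'))=\tr(A_i(M^2-M'^2))$. So $\hat b$ estimates these numbers and is accurate at scale $\rho$. In particular, $\hat b(0)$ estimates $\tau-\tau'$. Also, $\hat a$ estimates the numbers $\tr(A_iM'^2)$ and each $\hat\tau_l$ estimates $\tau$, accurately at scale $1$.

For large $c_0$ we have $\E(1-\hat\tau_l)^2\le1/4$. Replace the factors of $\prod_{l\le p}(1-\hat\tau_l)$ by $1-\tau$ one at a time. By independence, the bias and the root mean squared error of this product, as an estimate of $(1-\tau)^p$, are at most $p2^{1-p}$ times those of $\hat\tau_1$. Moreover, $\sum_{p>J}|1-\tau|^p\le1/K$. Hence $\hat\iota$ and $\hat\iota'$ estimate $1/\tau$ and $1/\tau'$ accurately at scale $1$. Now
\[
X-X'=\frac1\tau\Bigl(M^2-M'^2-\frac{\tau-\tau'}{\tau'}M'^2\Bigr),
\]
and $\hat b,\hat a,\hat\iota,\hat\iota'$ are independent. Therefore $\hat v$ estimates the numbers $\tr(A_i(X-X'))$ accurately at scale $\rho$. For large $c_0$, its bias is at most $\theta\rho/N$, and $\E\norm{\hat v-\E\hat v}_\infty^2\le\theta^2\rho^2/(2k^2)$.

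The matrix $\hat A$ has mean $A(y-y')$, and $\norm{y-y'}_1\le2\rho$ by Lemma~\ref{lem:dist}. Statement 1 of Lemma~\ref{lem:known} gives $\E\norm{\hat A-\E\hat A}^2\le16\kappa\rho^2/q\le\theta^2\rho^2/(2k^2)$. This proves both bounds.

Finally, there are $\tO(1)$ calls to $\Trace$. Each uses $\tO(k)$ products with exponentials, $\tO(nk^2)$ operations to form $W$, and $\tO(nk+mkN)$ operations for Lemma~\ref{lem:sample}.
\end{proof}

\section{Main algorithm and proofs of main theorems}\label{sec:main}

The solver is Algorithm~\ref{alg:main}. It runs for $L$ epochs of $N$ steps, with parameters
\[
\lambda_\ell=16\cdot2^{-\ell}\quad(0\le\ell\le L),\qquad\mu=\frac{136(L+1)}{N}.
\]
Epoch $e$ starts at $z^{(e)}=\Gamma(h^{(e)})$ with an estimate $f^{(e)}$ of $\Phi(z^{(e)})$. The pairs $a_0,\ldots,a_L$ are the anchors.

\begin{algorithm}[ht]
\SetKwInOut{Input}{input}
\Input{Row-product access to $A_1,\ldots,A_m$, and $N=2^L$}
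$h^{(0)}\leftarrow0$. Let $f^{(0)}$ be the average of $\lceil4\kappa N^2\rceil$ independent pairs $\bigl(A_i,-(A_1(j,j),\ldots,A_m(j,j))\bigr)$, where $i\in\{1,\ldots,m\}$ and $j\in\{1,\ldots,n\}$ are uniform\;
\For{$e=0,\ldots,L-1$}{
 $a_\ell\leftarrow h^{(e)}$ for $0\le\ell\le L$\;
 \For{$t=1,\ldots,N$}{
  $d_\ell\leftarrow\Diff(a_\ell,a_{\ell+1},2^\ell)$ for each $0\le\ell<L$ such that $2^\ell$ divides $t-1$\;\label{step:levels}
  $p_t\leftarrow f^{(e)}+\sum_{\ell<L}d_\ell$ and $h_t\leftarrow\bigl(p_t+\sum_{\ell\le L}\lambda_\ell a_\ell\bigr)\big/\bigl(\mu+\sum_{\ell\le L}\lambda_\ell\bigr)$\;\label{step:prox}
  $c_t\leftarrow\Diff(h_t,a_0,1)$, and then $a_0\leftarrow h_t+c_t/16$\;\label{step:correct}
  $a_\ell\leftarrow2^{-\ell}(h_{t-2^\ell+1}+\cdots+h_t)$ for each $1\le\ell\le L$ such that $2^\ell$ divides $t$\;\label{step:average}
 }
 $h^{(e+1)}\leftarrow a_L$ and $f^{(e+1)}\leftarrow f^{(e)}+\Diff(h^{(e+1)},h^{(e)},N)$\;\label{step:epoch}
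}
Obtain $M$ from $h^{(L)}$ as in step~\ref{step:scale} of Algorithm~\ref{alg:diff}, and compute $U=M\cdot\Sketch(M,N)$\;
Output $V=U/\norm{U}_F$ (any unit vector if $U=0$) and the vector part $y$ of $\Gamma(h^{(L)})$\;
\caption{Solving the normalized SDP\label{alg:main}}
\end{algorithm}

The algorithm never corrects the errors $E_e=f^{(e)}-\Phi(z^{(e)})$. We therefore compare it with the solution of a regularized problem that is perturbed by the \emph{final} error $E_L$. Let $u\in\cZ$ and $h^*$ satisfy
\begin{align}\label{eq:fixed}
u=\Gamma(h^*),\qquad\mu h^*=\Phi(u)+E_L.
\end{align}
Such a $u$ exists by Brouwer's theorem. It is unique by statement 3 of Lemma~\ref{lem:dist}, since $\ip{\Phi(z)}{z}=0$. Note that $u$ depends on all random choices made in the $L$ epochs. Put $\Delta_e=D(u\|z^{(e)})$. All expectations below are finite, by Lemma~\ref{lem:diff} and statement 4 of Lemma~\ref{lem:dist}.

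\begin{lemma}\label{lem:epoch}
For $0\le e<L$, it holds that
\[
\E\Delta_{e+1}\le\frac18\E\Delta_e+\frac{2}{\mu^2}\E\norm{E_L-E_e}^2+\frac{6\xi^2}{\mu}.
\]
\end{lemma}
\begin{proof}
We first check that all pairs passed to $\Diff$ are admissible. The coefficients of the matrix parts of $p_t$ and $c_t$ have $\ell_1$-norm $O(L)$. So each step increases the largest such norm among the iterates and anchors by $O(L)$, and this norm is always $O(L^2N)$. The whole algorithm samples $\tO(N^2+L\sum_{\ell\le L}(N/2^\ell)4^\ell)=\tO(N^2)$ constraints.

Fix the epoch $e$. Let $z_t=\Gamma(h_t)$, and let $z_{\ell,t}$ be the value of $\Gamma(a_\ell)$ at the start of step $t$. Define
\[
S=\sum_{t=1}^N\sum_{\ell=0}^L2^{-\ell}D(z_t\|z_{\ell,t}).
\]

\emph{The effect of the anchors.} Step~\ref{step:prox} says that $p_t-\mu h_t=\sum_\ell\lambda_\ell(h_t-a_\ell)$. By statement 3 of Lemma~\ref{lem:dist},
\begin{align}\label{eq:prox}
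\ip{p_t-\mu h_t}{u-z_t}=\sum_{\ell=0}^L\lambda_\ell\bigl(D(u\|z_{\ell,t})-D(u\|z_t)-D(z_t\|z_{\ell,t})\bigr).
\end{align}
The same identity for step~\ref{step:correct}, followed by statement 1 of Lemma~\ref{lem:dist}, gives
\begin{align}
\ip{c_t}{u-z_t}&=16\bigl(D(u\|z_t)-D(u\|z_{0,t+1})-D(z_{0,t+1}\|z_t)\bigr)+\ip{c_t}{z_{0,t+1}-z_t}\nonumber\\
&\le16\bigl(D(u\|z_t)-D(u\|z_{0,t+1})\bigr)+\norm{c_t}^2/16.\label{eq:correct}
\end{align}
Add Eqns.~\eqref{eq:prox} and \eqref{eq:correct} and sum over $t$. At level $0$, the terms involving $u$ telescope. At a level $\ell\ge1$, consider a block of $2^\ell$ steps during which the anchor is fixed. By convexity and step~\ref{step:average}, the average of $D(u\|z_t)$ over the block is at least $D(u\|\Gamma(a_\ell))$ for the next value of $a_\ell$. So these terms telescope too, and
\begin{align}\label{eq:regret}
\sum_t\ip{p_t+c_t-\mu h_t}{u-z_t}\le16(L+1)\Delta_e-16S+\frac1{16}\sum_t\norm{c_t}^2.
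\end{align}
This holds for every outcome of the random choices, so it does not matter that $u$ is random.

\emph{The size of the differences.} Index the calls to $\Diff$ in steps~\ref{step:levels} and \ref{step:correct} by $\alpha$, in the order of execution. There are at most $3N$ of them. Let $I_\alpha$ be the set of times $t$ at which the result of call $\alpha$ is used. Its size $k_\alpha$ equals the third argument of the call. Let $\rho_\alpha$ be the number $\rho$ of Lemma~\ref{lem:diff}. For a call at level $\ell$ in step~\ref{step:levels}, and for every $t\in I_\alpha$, the triangle inequality gives
\[
(\rho_\alpha-\xi)^2\le2D(z_t\|z_{\ell,t})+2D(z_t\|z_{\ell+1,t}).
\]
Averaging over $t\in I_\alpha$ and summing over these calls gives at most $2S+4S$. The calls in step~\ref{step:correct} add at most $S$. Hence
\begin{align}\label{eq:P}
P:=\sum_\alpha\rho_\alpha^2\le14S+6N\xi^2.
\end{align}
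By Lemmas~\ref{lem:dist} and \ref{lem:diff}, we also have $\sum_t\E\norm{c_t}^2\le(2+2\theta)^2\E P\le9\E P$.

\emph{The estimation errors.} Write the error of call $\alpha$ as $b_\alpha+w_\alpha$, where $b_\alpha$ is its mean given everything before the call. The targets of the calls used at time $t$ telescope, so
\[
p_t+c_t=\Phi(z_t)+E_e+\sum_{\alpha:\,t\in I_\alpha}(b_\alpha+w_\alpha).
\]
By Eq.~\eqref{eq:fixed}, $\Phi(z_t)+E_L-\mu h_t=\Phi(z_t-u)+\mu(h^*-h_t)$. The inner product of this pair with $u-z_t$ is $\mu(D(u\|z_t)+D(z_t\|u))$. With $v_t=E_L-E_e-\sum_{\alpha:\,t\in I_\alpha}b_\alpha$, we obtain
\begin{multline}\label{eq:master}
\mu\sum_t\bigl(D(u\|z_t)+D(z_t\|u)\bigr)\\
=\sum_t\ip{p_t+c_t-\mu h_t}{u-z_t}+\sum_t\ip{v_t}{u-z_t}+\sum_\alpha\sum_{t\in I_\alpha}\ip{w_\alpha}{z_t-u}.
\end{multline}
We have $\ip{v_t}{u-z_t}\le\norm{v_t}^2/\mu+\mu D(z_t\|u)$. Each $t$ lies in $L+1$ of the sets $I_\alpha$, and $\norm{b_\alpha}\le\theta\rho_\alpha/N$. Thus $\norm{v_t}^2\le2\norm{E_L-E_e}^2+2(L+1)\theta^2P/N^2$, and
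\begin{align}\label{eq:bias}
\sum_t\ip{v_t}{u-z_t}\le\mu\sum_tD(z_t\|u)+\frac{2N}{\mu}\norm{E_L-E_e}^2+\theta^2P.
\end{align}

For the last sum in Eq.~\eqref{eq:master}, let $x_\alpha$ be the image under $\Gamma$ of the first argument of call $\alpha$. Split
\[
z_t-u=(z_t-x_\alpha)+(x_\alpha-z^{(e)})+(z^{(e)}-u).
\]
The middle term is determined before the call, so its contribution has mean zero. The first term vanishes for the calls in step~\ref{step:correct}. For the other calls, $\ip{w_\alpha}{z_t-x_\alpha}\le k_\alpha\norm{w_\alpha}^2+D(z_t\|x_\alpha)/k_\alpha$. So the first term contributes at most $\sum_\alpha k_\alpha^2\norm{w_\alpha}^2+S$. The third term contributes at most $\norm{\sum_\alpha k_\alpha w_\alpha}^2+\Delta_e$. The $w_\alpha$ are martingale differences with $\sum_\alpha k_\alpha^2\E\norm{w_\alpha}^2\le\theta^2\E P$. By statement 1 of Lemma~\ref{lem:known},
\begin{align}\label{eq:noise}
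\E\sum_\alpha\sum_{t\in I_\alpha}\ip{w_\alpha}{z_t-u}\le\E S+\E\Delta_e+(\kappa+1)\theta^2\E P.
\end{align}

Finally, $N\Delta_{e+1}\le\sum_tD(u\|z_t)$ by convexity. Substituting Eqns.~\eqref{eq:regret}, \eqref{eq:bias}, and \eqref{eq:noise} into Eq.~\eqref{eq:master} gives
\[
\mu N\,\E\Delta_{e+1}\le17(L+1)\E\Delta_e+\frac{2N}{\mu}\E\norm{E_L-E_e}^2-15\,\E S+\Bigl(\frac9{16}+(\kappa+2)\theta^2\Bigr)\E P.
\]
The coefficient of $\E P$ is less than $1$. By Eq.~\eqref{eq:P}, the last two terms sum to at most $6N\xi^2$. Dividing by $\mu N=136(L+1)$ proves the lemma.
\end{proof}

\mainupper*

\begin{proof}
We first show that $z^{(L)}$ is close to $u$. Let $\bar\Delta_e=\max_{e\le e'\le L}\E\Delta_{e'}$. The call in step~\ref{step:epoch} has error $E_{e+1}-E_e$. Its parameter $\rho$ is at most $\sqrt{\Delta_e}+\sqrt{\Delta_{e+1}}+\xi$, and also at most $3$. By Lemma~\ref{lem:diff}, Minkowski's inequality, and $2\theta\le1$,
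\begin{align}\label{eq:drift}
\bigl(\E\norm{E_L-E_e}^2\bigr)^{1/2}\le\frac LN\min\bigl\{2\bar\Delta_e^{1/2}+\xi,\ 3\bigr\}.
\end{align}
Thus $2\E\norm{E_L-E_e}^2/\mu^2\le\bar\Delta_e/8+\xi^2$, and Lemma~\ref{lem:epoch} gives $\E\Delta_{e+1}\le\bar\Delta_e/4+N^{-2}$. Since $\bar\Delta_e$ is non-increasing in $e$, it follows that
\[
\bar\Delta_{e+1}\le\bar\Delta_e/4+N^{-2}.
\]
We have $\bar\Delta_0=\max\{\E\Delta_0,\bar\Delta_1\}$ and $\Delta_0\le\ln(mn)$, so $\bar\Delta_0\le\ln(mn)$. Therefore $\E\Delta_L\le(\ln(mn)+2)/N^2$.

Next we show that $u$ has a small gap. Statement 1 of Lemma~\ref{lem:known} gives $\E\norm{E_0}\le1/N$, so $\E\norm{E_L}\le(3L+1)/N$ by Eq.~\eqref{eq:drift}. For every $z\in\cZ$, Eq.~\eqref{eq:fixed} gives
\[
\ip{\Phi(u)}{z}=\ip{\Phi(u)}{z-u}=\mu\ip{\ln u}{z-u}-\ip{E_L}{z-u}\le\mu\ln(mn)+4\norm{E_L},
\]
where we used $\ln u\preceq0$ and $-\ip{\ln u}{u}\le\ln(mn)$. By Lemma~\ref{lem:dist}, $\gap(z^{(L)})\le\gap(u)+4\sqrt{\Delta_L}$. Hence
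\begin{align}\label{eq:gap}
\E\gap(z^{(L)})=O(L\log(mn)/N).
\end{align}

Now write $z^{(L)}=(X,y)$, $\tau=\tr M^2\ge3/4$, and $\alpha_i=\tr(U^TA_iU)$. Lemma~\ref{lem:sketch} with $B=C=M$ shows that $\zeta:=\max_{0\le i\le m}|\alpha_i-\tau\tr(A_iX)|$ has mean $O(\log m/N)$. This includes the error $O(n\eta)$ from computing $U$. Since $\alpha_i=\alpha_0\tr(A_iVV^T)$ and $|\alpha_0-\tau|\le\zeta$, we get
\[
|\tr(A_iVV^T)-\tr(A_iX)|\le2\zeta/\tau.
\]
So Eq.~\eqref{eq:gap} also holds for $(VV^T,y)$. Choose $N=\tO(1/\epsilon)$ so that the expected gap is at most $\epsilon/20$. By Markov's inequality, the modified run succeeds with probability at least $0.95$, and the true run with probability at least $0.94$.

The third arguments of all calls to $\Diff$ sum to $O(L^2N)$. By Lemma~\ref{lem:diff}, these calls cost $\tO(nN^3+mN^2)$ in total. The initialization costs $\tO(mN^2)$, the updates of the coefficients cost $\tO(mN)$, and the final sketch costs $\tO(nN^3+mN)$.
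\end{proof}

We turn to the lower bound. For the term $n/\epsilon^3$, we force every solution to reveal about $n/\epsilon$ numbers, each of which is a sum of about $1/\epsilon^2$ independent input entries. For the term $m/\epsilon^2$, we hide one slightly biased constraint.

\mainlower*

\begin{proof}
Suppose that the algorithm always stops after $q$ row products and outputs a density matrix. We give two input distributions, one for each term. Throughout, $\epsilon_0$ is sufficiently small.

\emph{The term $n/\epsilon^3$.} Let $d$ be the power of two in $(1/(24\epsilon),1/(12\epsilon)]$, and let $n'=n-d$. We write matrices in blocks indexed by $0$ and $1$ according to $\bbr^d\oplus\bbr^{n'}$. Let $G_1,\ldots,G_{d^2}$ be independent $n'\times d$ standard Gaussian matrices. Then $G=\frac1d\sum_tG_t$ is also standard Gaussian. The constraints are
\[
A_t=\frac{1}{3\sqrt{n'}}\begin{pmatrix}0&G_t^T\\G_t&0\end{pmatrix}-\frac{1}{6d}I\quad(1\le t\le d^2),\qquad\text{and}\qquad\pm\begin{pmatrix}P&0\\0&0\end{pmatrix},
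\]
where $P$ ranges over the real symmetric $d\times d$ tensor products of Pauli matrices other than $I$. These are at most $3d^2\le m$ matrices, and the remaining constraints are zero.

Given $G$, the variable $\ip{G_t}{G}/\norm{G}_F$ is Gaussian with mean $\norm{G}_F/d$ and variance at most $1$. Since $n'\ge d^3$, standard Gaussian tail bounds show that with probability at least $0.99$, for all $t$,
\begin{align}\label{eq:good}
\norm{G_t}\le2\sqrt{n'},\qquad\norm{G}\le2\sqrt{n'},\qquad\ip{G_t}{G}/\norm{G}_F\ge\tfrac12\sqrt{n'/d}.
\end{align}
On this event, all constraints have norm at most $1$. Let $V^*$ have the blocks $I/\sqrt{2d}$ and $G/(\sqrt2\norm{G}_F)$. The density matrix $V^*V^{*T}$ has nonnegative inner product with every constraint, so $\val\ge0$.

Let $X$ be the output, and factor it as $X=VV^T$, where $V$ has the blocks $V_0$ and $V_1$. Let $\Pi$ project onto the eigenvectors of $X_{00}=V_0V_0^T$ with eigenvalues above $2^{11}/d$. Put $Y=X_{10}(I-\Pi)$. This matrix is determined by the output, and it always satisfies
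\begin{align}\label{eq:Y}
\norm{Y}_F^2\le\norm{V_1}_F^2\,\norm{(I-\Pi)V_0}^2\le2^{11}/d.
\end{align}
Suppose that Eq.~\eqref{eq:good} holds and $X$ is $\epsilon$-optimal, which happens with probability at least $1/2$. Averaging the inequalities $\tr(A_tX)\ge-\epsilon$ over $t$ gives $\ip{G}{X_{10}}\ge\sqrt{n'}/8$. The matrices $P/\sqrt d$, together with $I/\sqrt d$, form an orthonormal basis of the symmetric matrices. Hence $\norm{X_{00}}_F^2\le(1+d^2\epsilon^2)/d\le2/d$, and so $\norm{\Pi V_0}_F^2=\tr(\Pi X_{00})\le2^{-10}$. Therefore
\[
\ip{G}{Y}\ge\sqrt{n'}/8-\norm{G}\,\norm{V_1}_F\,\norm{\Pi V_0}_F\ge\sqrt{n'}/16.
\]
We conclude that $\E\ip{G}{Y}^2\ge n'/2^9$.

On the other hand, a row product reveals at most one linear functional of one matrix $G_t$. We may assume that the functionals applied to each $G_t$ are orthonormal. Then, given the past, each answer is a standard Gaussian $g$. It changes the conditional mean of $G$ by $gB/d$, where $B$ is the matrix of the functional and $\norm{B}_F=1$. These changes are martingale differences, so the final conditional mean has expected squared Frobenius norm at most $q/d^2$. The conditional covariance of $G$ is at most the identity. By Eq.~\eqref{eq:Y},
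\[
\E\ip{G}{Y}^2\le\frac{2^{11}}{d}\Bigl(\frac{q}{d^2}+1\Bigr).
\]
Comparing the two bounds gives $q\ge2^{-20}n'd^3-d^2=\Omega(n/\epsilon^3)$.

\emph{The term $m/\epsilon^2$.} Let $x_0=(1,\ldots,1)^T/\sqrt n$ and $A_1=x_0x_0^T-I$. The matrices $A_2,\ldots,A_m$ are diagonal with independent $\pm1$ entries. The entries have mean $0$, except in one uniformly chosen matrix $A_*$, where they have mean $-a$ with $a=40\epsilon$. A row product reveals at most one of these entries.

Let $x$ be the unit vector in the direction of $x_0+aA_*x_0$. Then $x^TA_1x\ge-2a^2\ge-\epsilon$, and $x(j)^2\le2/n$ for all $j$. By Hoeffding's inequality and $n\ge\epsilon^{-3}\ln m$, with probability at least $0.99$ we have $x_0^TA_*x_0\ge-3a/2$, and $x^TA_ix\ge-\epsilon$ for all unbiased $A_i$. In this case $x^TA_*x$, which is a positive multiple of $(1+a^2)x_0^TA_*x_0+2a$, is nonnegative. Then $\val\ge-\epsilon$, and an $\epsilon$-optimal $X$ must satisfy
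\begin{align}\label{eq:need}
x_0^TXx_0\ge1-2\epsilon,\qquad\tr(A_*X)\ge-2\epsilon.
\end{align}

Let $q_0=\lfloor10^{-5}/\epsilon^2\rfloor$, and suppose that $q\le(m-1)q_0/10$. If $A_*$ were unbiased as well, the algorithm would read more than $q_0$ of its entries with probability at most $1/10$, by symmetry and Markov's inequality. This event depends on $A_*$ only through the first $q_0$ entries read from it. By Pinsker's inequality, the bias changes its probability by at most $\sqrt{q_0a^2/2}<1/10$.

Now fix the index of $A_*$ and a complete transcript in which at most $q_0$ entries of $A_*$ are read. Suppose that the output $X$ satisfies the first inequality of Eq.~\eqref{eq:need}. Let $\mathcal J$ consist of the positions read from $A_*$ and all $j$ with $X(j,j)\ge\epsilon^2$. Then $|\mathcal J|\le2/\epsilon^2\le2\epsilon n$. Splitting $X^{1/2}$ into $x_0x_0^TX^{1/2}$ and $(I-x_0x_0^T)X^{1/2}$ gives
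\[
\sum_{j\in\mathcal J}X(j,j)\le\bigl(\sqrt{|\mathcal J|/n}+\sqrt{2\epsilon}\bigr)^2\le8\epsilon.
\]
The entries of $A_*$ outside $\mathcal J$ are still independent with mean $-a$. Thus $\sum_{j\notin\mathcal J}X(j,j)A_*(j,j)$ has mean at most $-20\epsilon$ and variance at most $\epsilon^2$. The second inequality of Eq.~\eqref{eq:need} requires this sum to be at least $-10\epsilon$. By Chebyshev's inequality, this has probability at most $0.01$.

Altogether, the algorithm succeeds with probability at most $0.01+0.2+0.01<2/3$, a contradiction. Hence $q=\Omega(m/\epsilon^2)$.
\end{proof}

\subsection{When the program is in standard form}\label{subsec:standard}

Consider the problem of maximizing $\tr(CX)$ subject to $\tr(A_iX)\le b_i$ and $X\succeq0$. Assume that $C$ is accessed like the $A_i$, that $\norm{C}\le1$, and that an optimal solution has trace at most $R_p$. As in~\cite{BDGV26}, given a bound $R_d\ge1$ on the dual radius, we seek $X\succeq0$ with $\tr X\le R_p$, objective value at least $\mathrm{OPT}-\varepsilon$, and constraint violations at most $\varepsilon/R_d$. We may assume $|b_i|\le R_p$.

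For a guess $g\in[-R_p,R_p]$, apply Theorem~\ref{thm:upper} with $\epsilon=1/(12\gamma)$ to the $(n+1)\times(n+1)$ matrices
\[
\tfrac12\bigl((b_i/R_p)I-(A_i\oplus0)\bigr)\qquad\text{and}\qquad\tfrac12\bigl((C\oplus0)-(g/R_p)I\bigr).
\]
Estimate the smallest inner product of $VV^T$ with these matrices to error $\epsilon$, by taking medians of the estimates of Lemma~\ref{lem:sample} with $r=K=\tO(\gamma)$. Repeat this logarithmically many times, and accept $g$ if some estimate is at least $-2\epsilon$.

If $g\le\mathrm{OPT}$, then $\val\ge0$, so $g$ is accepted with high probability. If $g$ is accepted, let $X$ be $R_p$ times the leading $n\times n$ block of the corresponding $VV^T$. With high probability, its violations are at most $6R_p\epsilon\le\varepsilon/R_d$, and $\tr(CX)\ge g-\varepsilon/2$. Binary search finds an accepted $g\ge\mathrm{OPT}-\varepsilon/2$. The total time is $\tO(ns\gamma^3+ms\gamma^2)$.

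\subsection{When there are few constraints or the matrices are dense}\label{subsec:dense}

In these cases, it is cheaper to multiply by $H$ exactly than to use Lemma~\ref{lem:exp}. One product takes time $O(mns)$ from the coefficients. It takes time $O(n^2)$ if we store the matrix parts in Algorithm~\ref{alg:main} explicitly, which costs $\tO(n^2N+nsN^2)$ in total. Both tasks of Lemma~\ref{lem:exp} can be done with $\tO(\sqrt\Lambda)$ such products, by the Lanczos method~\cite{KW92} and by polynomial approximation of the exponential~\cite{OSV12}. Here $\Lambda=\tO(N)$, and the rest of the algorithm is unchanged. Choosing the best implementation gives time
\[
\tO\left(\frac{ns}{\epsilon^{1.5}}\min\left\{\frac{1}{\epsilon^{1.5}},\,m,\,\frac ns\right\}+\frac{(m+n)s}{\epsilon^2}\right).
\]
Thus the terms that depend on $n$ improve on the first term of Eq.~\eqref{eq:bdgv} in all three of its regimes.

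\end{document}
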